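\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\title[Limit cocycles of translation flows]{Hausdorff dimension and local times of the limit cocycles of translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a typical translation surface of genus $g\geqslant 2$, and let $1=\theta_1>\dots>\theta_g$ be the positive Kontsevich--Zorich exponents. The ergodic integrals of the vertical flow on $X$ are governed by Bufetov's H\"older cocycles $\Phi_v$, which are indexed by the unstable cohomology classes $v$. We prove that the graph of each non-zero cocycle has Hausdorff dimension
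\[
	2-\theta_i ,
\]
where $\theta_i$ is the smallest exponent present in $v$. The proof rests on an entropy estimate, obtained by comparing two surfaces with the same horizontal foliation. We deduce that the cocycle appearing in Bufetov's limit theorem has a local time, and we determine the dimension of its level sets and the time which ergodic integrals spend near a typical value. We also show that in genus two Bufetov's limit distributions are almost surely singular continuous.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and earlier results}

Fix a connected component of a stratum of translation surfaces of area one and genus $g\geqslant 2$. The phrase ``almost every $X$'' refers to its Masur--Veech measure. Let $(f_t)$ be the vertical flow on $X$. By Forni \cite{Forni} and Avila and Viana \cite{AV}, the top $g$ Kontsevich--Zorich exponents satisfy
\[
	1=\theta_1>\theta_2>\dots>\theta_g>0 .
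\]
Let $u_1,\dots,u_g\in H^1(X,\R)$ be corresponding Oseledets vectors, and put
\[
	E_i:=\operatorname{span}(u_1,\dots,u_i),\qquad E_i^0:=\operatorname{span}(u_2,\dots,u_i),\qquad E_0:=\{0\}.
\]

Bufetov \cite{Bufetov} attached to each $v\in E_g$ a continuous additive cocycle $\Phi_v(x,t)$ over $(f_t)$. It is linear in $v$ and does not change when the vertical segment is slid horizontally. If a loop consists of horizontal and vertical segments, then the signed sum of $\Phi_v$ over its vertical sides is the value of $v$ on the loop. He proved that for almost every $X$ and every Lipschitz function $F$ there is a $v(F)\in E_g$ such that
\begin{equation}\label{eq:approx}
	\int_0^T F(f_tx)\,dt=\Phi_{v(F)}(x,T)+O_\eps(1+T^\eps)\qquad\text{for every }\eps>0 .
\end{equation}
This refines the deviation theorems of Zorich \cite{Zorich97} and Forni \cite{Forni}. Such functions also appear as the limit shapes of Marmi, Moussa and Yoccoz \cite{MMY}.

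The function $t\mapsto\Phi_{u_1}(x,t)$ is linear. For $v\in E_i\setminus E_{i-1}$ the function $t\mapsto\Phi_v(x,t)$ is H\"older continuous with every exponent below $\theta_i$, so its graph has dimension at most $2-\theta_i$. We study whether the Hausdorff dimension attains this bound. As far as we know, this has been open even for $i=2$.

Equality is not automatic. The graph is assembled from translates of finitely many affinely contracted pieces, and for such sets the Hausdorff dimension can be smaller than the box dimension. This happens for most of McMullen's carpets \cite{McMullen}, and for the graphs which Przytycki and Urba\'nski \cite{PU} associate with Pisot numbers.

\begin{remark}
For Weierstrass-type functions the corresponding problem is now well understood. Ledrappier \cite{Ledrappier} reduced it to the distribution of a random direction of projection. Solutions in increasing generality are given in \cite{BBR,Shen,RS,LPTX,Liu}, and strongly irreducible planar self-affine sets are treated in \cite{BHR}. In those settings the pieces of one generation are sheared or rotated in many different ways. For $\Phi_v$ there is only one direction in each generation, so those results do not apply.
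\end{remark}

\subsection{Main results}
Throughout, vertical segments $\{f_tx:0\leqslant t\leqslant T\}$ have positive length and avoid the singularities. Given such a segment, let $\Gamma_v$ be the graph of $t\mapsto\Phi_v(x,t)$ over $[0,T]$. Let $\mu_v$ be the lift of Lebesgue measure to $\Gamma_v$, and let $\nu_v$ be the occupation measure, that is, the image of Lebesgue measure under $t\mapsto\Phi_v(x,t)$.

\begin{theorem}[Dimension formula]\label{thm:dim}
For almost every $X$, every $1\leqslant i\leqslant g$, every $v\in E_i\setminus E_{i-1}$ and every vertical segment,
\[
	\dim_H\Gamma_v=\dim_B\Gamma_v=2-\theta_i .
\]
Moreover, $\mu_v$ and $\nu_v$ are exact dimensional, of dimensions $2-\theta_i$ and $1$ respectively.
\end{theorem}

Observables of mean zero correspond to the classes in $E_g^0$. For these we obtain local times.

\begin{theorem}\label{thm:local}
For almost every $X$, every $2\leqslant i\leqslant g$, Lebesgue almost every $v\in E_i^0$ and every vertical segment, the measure $\nu_v$ is absolutely continuous, and
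\[
	\dim_H\{s\in[0,T]:\Phi_v(x,s)=\Phi_v(x,t)\}=1-\theta_i\qquad\text{for almost every }t\in[0,T].
\]
In particular, this holds for $v=u_2$.
\end{theorem}

The estimate behind Theorem \ref{thm:dim} can also be read at large scales. It then says that ergodic integrals spread evenly over their range, up to a factor $T^{o(1)}$.

\begin{theorem}\label{thm:integrals}
The following holds for almost every $X$. Let $F$ be Lipschitz with $v(F)\neq0$, and let $\theta$ be the largest exponent present in $v(F)$. Let $x$ have an infinite forward orbit and let $\eps>0$. Then
\[
	T^{1-\theta-\eps}\leqslant\Big|\Big\{s\in[0,T]:\Big|\int_t^sF(f_ax)\,da\Big|\leqslant1\Big\}\Big|\leqslant T^{1-\theta+\eps}
\]
for all $t\in[0,T]$ outside a set of measure $o(T)$.
\end{theorem}

In these theorems the point is fixed and the time varies. In the limit theorem of \cite{Bufetov} the time is fixed and the point is random. The limit distributions are then the normalised laws of $\Phi_{u_2}(\,\cdot\,,1)$ with respect to area, taken along the Teichm\"uller orbit. In genus two they behave in the opposite way.

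\begin{theorem}\label{thm:singular}
Suppose $g=2$. For almost every $X$, the law of $\Phi_{u_2}(\,\cdot\,,1)$ is singular and has no atoms.
\end{theorem}

Sections \ref{sec:entropy} and \ref{sec:comparison} establish the entropy estimate. Theorems \ref{thm:dim}--\ref{thm:integrals} are derived from it in Section \ref{sec:dim}, and Theorem \ref{thm:singular} is proved in Section \ref{sec:two}.

\begin{remark}
We follow Ledrappier \cite{Ledrappier} in separating the data which determine a graph from the data which determine the direction of projection. The passage from entropy growth to concentration in Subsection \ref{subsec:conc} follows Hochman \cite{Hochman}. To finish as in \cite{Hochman}, one would need exponential separation for the vectors $u_i$, which are only known to depend measurably on $X$. We compare two nearby directions instead. A comparison of nearby projections also underlies Wu's theorem on exceptional directions \cite{Wu}.
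\end{remark}

\begin{remark}
We do not prove that $\nu_{u_i}$ is absolutely continuous for $i\geqslant3$, and we do not determine the type of the limit distributions for $g\geqslant3$. Our argument also does not cover surfaces on Teichm\"uller curves, where property (Z3) below fails.
\end{remark}

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item Logarithms are taken to base $2$.
\item $|A|$ is the Lebesgue measure of a set $A$, and $|v|$ is the maximum norm of a vector $v$.
\item Functions on $[0,1]$ are regarded as random variables with respect to Lebesgue measure.
\item $\cD_k$ is the partition of $\R$ into dyadic intervals of length $2^{-k}$.
\end{itemize}

\subsection{Zippered rectangles}

We recall the standard coding of typical surfaces; see \cite{Veech}, \cite{Zorich96} and \cite[Sections 3 and 4]{AGY}. Inducing the inverse Rauzy--Veech map on a precompact section gives an invertible ergodic system $(\Omega,\PP,S)$ with $\PP(\Omega)=1$. Each $\omega\in\Omega$ defines a surface $X_\omega$, and the Teichm\"uller orbits through any subset of full $\PP$-measure contain almost every surface. The Teichm\"uller flow only rescales the time of $(f_t)$, so it suffices to prove Theorems \ref{thm:dim}--\ref{thm:integrals} for $\PP$-almost every $X_\omega$.

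The surface $X_\omega$ carries an increasing sequence $(I_n)_{n\in\Z}$ of horizontal segments. A \emph{tile of level $n$} is a vertical segment between two consecutive visits to $I_n$. The return map to $I_n$ is an exchange of intervals labelled by a fixed finite alphabet $\cA$, so every tile has a \emph{type} in $\cA$. Up to rescaling, level $n$ for $\omega$ is level $0$ for $S^n\omega$. The section can be chosen so that the following properties hold.

\begin{itemize}
\item[(Z1)] A tile of level $n$ and type $\alpha$ is a concatenation of tiles of level $n+1$ whose types spell a word $\zeta_{S^n\omega}(\alpha)$. Let $B(\omega)_{\alpha\beta}$ be the number of occurrences of $\beta$ in $\zeta_\omega(\alpha)$. The matrix $B(\omega)$ is invertible and has positive entries, and $b(\omega):=\log\max_\alpha\sum_\beta B(\omega)_{\alpha\beta}$ is integrable.
\item[(Z2)] Closing up the tiles of level $0$ along $I_0$ identifies $H^1(X_\omega,\R)$ with a fixed subspace of $\R^\cA$. Define $v^{(n)}$ by $v^{(0)}=v$ and $v^{(n)}=B(S^n\omega)v^{(n+1)}$. There is a $\chi>0$ such that, with $\chi_j:=\chi\theta_j$,
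\[
	\lim_{n\to\pm\infty}\frac1n\log|u_j^{(n)}|=-\chi_j .
\]
The value of $\Phi_v$ on a tile of level $n$ and type $\alpha$ is $v_\alpha^{(n)}$. The length of this tile is $h^{(n)}_\alpha$, where $h$ is a positive vector spanning $E_1$.
\item[(Z3)] We can write $\omega=(\omega^-,\lambda)$, where $\lambda$ is the vector of lengths of the intervals exchanged on $I_0$, normalised to lie in the unit simplex. The words $\zeta_{S^n\omega}(\alpha)$ with $n\geqslant0$ depend only on $\omega^-$. The conditional law of $\lambda$ given $\omega^-$ is absolutely continuous with respect to Lebesgue measure on the simplex.
\item[(Z4)] $\langle\lambda,u_j\rangle=0$ for $2\leqslant j\leqslant g$.
\end{itemize}

Here $\omega^-$ is the projective class of the suspension datum. Property (Z3) holds because the Masur--Veech measure lies in the Lebesgue class in the length and suspension data. Property (Z4) says that $\Phi_{u_j}$ has mean zero for $j\geqslant 2$.

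The space $E_i$ consists of the classes $v$ with $|v^{(n)}|\leqslant2^{-\chi_in+o(n)}$ as $n\to+\infty$. Hence it depends only on $\omega^-$, whereas the line $\R u_i$ depends on $\lambda$ as well when $i\geqslant2$.

\subsection{The cocycles on a tile}

For $v\in E_g$ and $\alpha\in\cA$ put
\[
	\phi^\omega_{v,\alpha}(t):=\Phi_v(x,th_\alpha)\qquad(0\leqslant t\leqslant1),
\]
where $x$ is the initial point of a tile of level $0$ and type $\alpha$. The tiles of level $n\geqslant0$ induce a partition $\xi_n$ of $[0,1]$, whose elements we also call tiles. Both $\xi_n$ and $\phi^\omega_{v,\alpha}$ depend on $\omega$ only through $\omega^-$. On a tile $[a,a+l]\in\xi_n$ of type $\beta$ we have
\begin{equation}\label{eq:selfaffine}
	\phi^\omega_{v,\alpha}(a+lt)=\phi^\omega_{v,\alpha}(a)+\phi^{S^n\omega}_{v^{(n)},\beta}(t).
\end{equation}
Every vertical segment is a finite union of pieces which can be slid horizontally into tiles of level $0$. It is therefore enough to study the functions $\phi^\omega_{v,\alpha}$.

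We define a norm on $E_g$ and, for $v\neq0$, an additive cocycle by
\[
	\|v\|_\omega:=\max_\alpha\big(\max\phi^\omega_{v,\alpha}-\min\phi^\omega_{v,\alpha}\big)\geqslant|v|,
	\qquad
	\rho_n(\omega,v):=\log\frac{\|v\|_\omega}{\|v^{(n)}\|_{S^n\omega}} .
\]
We omit the subscript of the norm when it is clear, and we normalise $\|u_j\|=1$.

\begin{lemma}\label{lem:rho}
For almost every $\omega$ and all $v=\sum_jc_ju_j\neq0$ the following hold.
\begin{enumerate}
\item $0\leqslant\rho_1(\omega,v)\leqslant b(\omega)$.
\item As $n\to+\infty$, $\rho_n(\omega,v)/n$ tends to $\min\{\chi_j:c_j\neq0\}$. As $n\to-\infty$, it tends to $\max\{\chi_j:c_j\neq0\}$.
\item All tiles of level $n$ have length $2^{-\chi n+o(|n|)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A tile of level $0$ consists of at most $2^{b(\omega)}$ tiles of level $1$, among which all types occur. This gives (1). By Birkhoff's theorem, $\rho_n(\omega,u_j)/n$ has a constant limit as $n\to\pm\infty$. The limit is $\chi_j$, because $\frac1n\log|u_j(S^n\omega)|\to0$ in probability. The $\chi_j$ are distinct, so (2) follows from the triangle inequality. Finally, (3) follows from (Z2) and $\min_\beta h^{(n)}_\beta\geqslant\max_\beta h^{(n+1)}_\beta$.
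\end{proof}

\subsection{Entropy at a given scale}

For a bounded real random variable $Y$ with law $\nu$ and for $s>0$ let
\[
	H(Y;s)=H(\nu;s):=\int_0^1H\big(\lfloor Y/s+z\rfloor\big)\,dz ,
\]
where the integrand is the Shannon entropy. We use the following elementary facts, in which the implied constants are absolute.

\begin{itemize}
\item[(E1)] $H(cY+c';|c|s)=H(Y;s)=H(\lfloor Y/s\rfloor)+O(1)$ for $c\neq0$. If $|Y-Y'|\leqslant s$, then $H(Y';s)=H(Y;s)+O(1)$. The map $(Y,s)\mapsto H(Y;s)$ is continuous for uniform convergence.
\item[(E2)] If $s\leqslant s'$, then $-O(1)\leqslant H(Y;s)-H(Y;s')\leqslant\log(s'/s)+O(1)$.
\item[(E3)] $H(\nu;s)$ is concave in $\nu$, and hence does not decrease under convolution. If $s\leqslant s'$ and $\nu=\sum_jq_j\nu_j$, where each probability measure $\nu_j$ is carried by an interval of length $2s'$, then
\[
	H(\nu;s)-H(\nu;s')\geqslant\sum_jq_jH(\nu_j;s)-O(1).
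\]
\item[(E4)] $\int-\log\nu([y-3s,y+3s])\,d\nu(y)\geqslant H(\nu;s)-O(1)$.
\end{itemize}

Property (E3) comes from the concavity of conditional entropy, and (E4) from Jensen's inequality. We also need Hochman's inverse theorem, which we state after averaging over components.

\begin{lemma}[{\cite[Theorem 2.7]{Hochman}}]\label{lem:inverse}
For every $\eps>0$ and $m\in\mathbb N$ there is a $\kappa>0$ such that the following holds for all large integers $\ell$. Suppose that $\nu,\eta$ are probability measures on $[0,1]$ with $H(\nu*\eta,\cD_\ell)<H(\nu,\cD_\ell)+\kappa\ell$. Then all but at most $\eps\ell$ of the integers $1\leqslant k\leqslant\ell$ satisfy
\[
	H(\nu,\cD_{k+m}|\cD_k)\geqslant(1-2\eps)m\qquad\text{or}\qquad H(\eta,\cD_{k+m}|\cD_k)\leqslant2\eps m .
\]
\end{lemma}

\section{Entropy of the occupation measures}\label{sec:entropy}

The goal of this section is to reduce the entropy estimate for all classes to the case of the Oseledets vectors. For $v\in E_g\setminus\{0\}$ and $n\geqslant0$ put
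\[
	H_n(\omega,v):=\min_\alpha H\big(\phi^\omega_{v,\alpha};\|v^{(n)}\|\big),\qquad
	D_n(\omega,v):=\rho_n(\omega,v)-H_n(\omega,v)+C_0 .
\]
Thus $D_n$ measures how far the entropy falls short of its largest possible value. It is continuous in $v$ and depends only on the line $\R v$. If the absolute constant $C_0$ is large enough, then (E2), (E3) and \eqref{eq:selfaffine} give
\begin{gather}
	0\leqslant D_n(\omega,v)\leqslant\rho_n(\omega,v)+C_0\leqslant\sum_{k<n}b(S^k\omega)+C_0,\label{eq:bound}\\
	D_{n+m}(\omega,v)\leqslant D_n(\omega,v)+D_m(S^n\omega,v^{(n)}).\label{eq:subadd}
\end{gather}
Consequently
\[
	\overline D{}^{\,i}_n(\omega):=\sup_{v\in E_i\setminus\{0\}}D_n(\omega,v)
\]
is an integrable subadditive sequence.

\begin{proposition}\label{prop:delta}
For each $i$ there is a $\delta_i\in[0,1]$ such that
\[
	\lim_{\ell\to\infty}\frac1\ell H(\phi^\omega_{u_i,\alpha};2^{-\ell})=\delta_i
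\]
for almost every $\omega$ and all $\alpha$. Moreover, $\frac1n\int D_n(\omega,u_i)\,d\PP\to(1-\delta_i)\chi_i$.
\end{proposition}

\begin{proof}
By Kingman's theorem, $D_n(\omega,u_i)/n$ converges almost surely and in $L^1$ to a constant in $[0,\chi_i]$. We write this constant as $(1-\delta_i)\chi_i$, so that $H_n(\omega,u_i)/n\to\delta_i\chi_i$.

Let $q=q(\omega)>0$ be the smallest ratio between the length of a tile of level $1$ and that of a tile of level $0$. Every type occurs in every word $\zeta_\omega(\alpha)$. So concavity gives, for each $\beta$,
\[
	H_{n+1}(\omega,u_i)\geqslant(1-q)\,H_n(S\omega,u_i)+q\,H\big(\phi^{S\omega}_{u_i,\beta};2^{-\rho_n(S\omega,u_i)}\big).
\]
The last entropy is at least $H_n(S\omega,u_i)$ by definition. It therefore equals $\delta_i\chi_in+o(n)$. The claim now follows from Lemma \ref{lem:rho}(2) and (E2).
\end{proof}

\begin{proposition}\label{prop:uniform}
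If $\delta_1=\dots=\delta_i=1$, then $\overline D{}^{\,i}_n/n\to0$ almost surely and in $L^1$.
\end{proposition}

\begin{proof}
Let $\eps>0$, and choose $m$ with $\sum_{j\leqslant i}\int D_m(\omega,u_j)\,d\PP<\eps m$. By continuity and dominated convergence, there is an $r\in(0,1)$ such that the function
\[
	Q(\omega):=\sup\{D_m(\omega,u_j+w):j\leqslant i,\ w\in E_i,\ \|w\|\leqslant r\}
\]
satisfies $\int Q\,d\PP<\eps m$.

Fix a typical $\omega$ and let $v=\sum_{j\leqslant i}c_ju_j\neq0$. All error terms below are uniform in $v$. For $0\leqslant k\leqslant n$, the $j$-th Oseledets component of $v^{(k)}$ has norm $|c_j|2^{-\chi_jk+o(n)}$. Since the $\chi_j$ are distinct, one component exceeds each of the others by the factor $g/r$, except when $k$ lies in a set $K$ of cardinality $o(n)$. For $k\notin K$ we thus have $D_m(S^k\omega,v^{(k)})\leqslant Q(S^k\omega)$.

For $k\in K$ we use \eqref{eq:bound}. By truncation and Birkhoff's theorem, the sum of an integrable function over any $o(n)$ of the points $S^k\omega$, $k\leqslant n$, is $o(n)$. Now apply \eqref{eq:subadd}, and average over the $m$ ways of cutting $[0,n]$ into blocks of length $m$ and two shorter end blocks. We obtain
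\[
	D_n(\omega,v)\leqslant\frac1m\sum_{k=0}^{n-m}D_m(S^k\omega,v^{(k)})+o(n)\leqslant\frac1m\sum_{k<n}Q(S^k\omega)+o(n)\leqslant\eps n+o(n).
\]
This proves almost sure convergence. Convergence in $L^1$ follows from Kingman's theorem.
\end{proof}

\section{Comparison of two surfaces}\label{sec:comparison}

In this section we prove the entropy estimate. We write $\overline D_n:=\overline D{}^{\,g}_n$.

\begin{lemma}[Entropy estimate]\label{lem:key}
We have $\delta_i=1$ for all $i$. Consequently $\overline D_n/n\to0$ almost surely and in $L^1$.
\end{lemma}

\subsection{Outline of the proof}

Fix a type $\alpha$. For $t\in[0,1]$ let $Y_n^v(t)$ be the value of $\phi^\omega_{v,\alpha}$ at the left endpoint of the tile $\xi_n(t)$. This variable is linear in $v$, and it depends on $\omega$ only through $\omega^-$. It satisfies
\begin{equation}\label{eq:Y}
	|Y_n^v|\leqslant\|v\|,\qquad|Y_n^v-\phi^\omega_{v,\alpha}|\leqslant\|v^{(n)}\| .
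\end{equation}

Suppose that $\delta_i<1$. We first show that $Y_n^{u_i}$ gains almost no entropy below its natural scale $2^{-\chi_in}$. We then vary $\lambda$ with $\omega^-$ fixed, and find two $i$-th Oseledets vectors $u,u'$ which are exponentially close, but not closer than a smaller exponential. The pair $(Y_n^u,Y_n^{u'})$ has hardly more entropy than $Y_n^u$ alone. It nevertheless determines $Y_n^{u-u'}$, which has substantially more entropy because $u-u'\in E_{i-1}$.

\subsection{Concentration}\label{subsec:conc}

In this subsection we assume $\delta:=\delta_i<1$. We write $\rho_n(\omega):=\rho_n(\omega,u_i)$, and we denote by $\nu^\omega_\beta$ the law of $\phi^\omega_{u_i,\beta}$. This law is carried by an interval of length $1$.

\begin{proposition}\label{prop:growth}
For every $\eps_0>0$ there is a $\kappa_0>0$ with the following property. For almost every $\omega$, all $\ell\geqslant\ell_0(\omega)$, all $\beta$, and all probability measures $\eta$ carried by an interval of length $1$,
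\[
	H(\eta;2^{-\ell})\geqslant\eps_0\ell\quad\Longrightarrow\quad H(\eta*\nu^\omega_\beta;2^{-\ell})\geqslant(\delta+\kappa_0)\ell .
\]
\end{proposition}

\begin{proof}
Choose $\eps>0$ with $3\eps+5\eps/(1-\delta)<\min(1,\eps_0)$. Let $\Omega_m$ be the set of $\omega$ with
\[
	\rho_1(\omega)\leqslant\eps m\qquad\text{and}\qquad\min_\gamma H(\nu_\gamma^{S\omega};2^{-(1-\eps)m})\geqslant(\delta-2\eps)m .
\]
By Proposition \ref{prop:delta} we have $\PP(\Omega_m)\to1$. Fix a large $m$ with $\int_{\Omega\setminus\Omega_m}(\rho_1+1)\,d\PP<\eps\chi_i$. Rounding $\ell$ changes the entropies by $O(1)$, so we take $\ell$ to be an integer. Translate $\eta$ and $\nu:=\nu^\omega_\beta$ into $[0,1]$, and put $a_k:=\frac1mH(\nu,\cD_{k+m}|\cD_k)$.

Given $k\geqslant1$, define $j$ by $\rho_j(\omega)<k\leqslant\rho_{j+1}(\omega)$. By \eqref{eq:selfaffine}, $\nu$ is an average of images of the measures $\nu_\gamma^{S^{j+1}\omega}$ under similarities of ratio $2^{-\rho_{j+1}(\omega)}\leqslant2^{-k}$. If $S^j\omega\in\Omega_m$, then $k+m-\rho_{j+1}(\omega)\geqslant(1-\eps)m$, and (E3) gives
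\[
	a_k\geqslant\delta-2\eps-O(1/m)\geqslant\delta-3\eps .
\]
Each $j$ corresponds to at most $\rho_1(S^j\omega)+1$ values of $k$. By Birkhoff's theorem, the last inequality therefore fails for at most $\eps\ell$ of the $k\leqslant\ell$, once $\ell$ is large.

On the other hand, $\sum_{k\leqslant\ell}a_k=H(\nu,\cD_\ell)+O(m)\leqslant(\delta+\eps)\ell$. Summing $a_k-\delta+3\eps$ over $k\leqslant\ell$, we find
\[
	(1-\delta)\cdot\#\{k\leqslant\ell:a_k\geqslant1-2\eps\}\leqslant5\eps\ell .
\]
Let $\kappa$ be given by Lemma \ref{lem:inverse}. If $H(\nu*\eta,\cD_\ell)<H(\nu,\cD_\ell)+\kappa\ell$, then that lemma yields
\[
	H(\eta,\cD_\ell)=\frac1m\sum_{k\leqslant\ell}H(\eta,\cD_{k+m}|\cD_k)+O(m)\leqslant\Big(3\eps+\frac{5\eps}{1-\delta}\Big)\ell+O(m).
\]
For large $\ell$ this contradicts the assumption on $\eta$. Since $H(\nu,\cD_\ell)=\delta\ell+o(\ell)$, we may take $\kappa_0=\kappa/2$.
\end{proof}

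\begin{proposition}\label{prop:conc}
For every $M>\chi_i$ we have $\frac1nH(Y_n^{u_i};2^{-Mn})\to\delta\chi_i$ in probability.
\end{proposition}

\begin{proof}
Put $s:=2^{-\rho_n(\omega)}$ and $\ell:=Mn-\rho_n(\omega)=(M-\chi_i)n+o(n)$. By \eqref{eq:Y} and Proposition \ref{prop:delta},
\begin{equation}\label{eq:natural}
	H(Y^{u_i}_n;s)=\delta\chi_in+o(n).
\end{equation}
By (E2), it remains to prove the upper bound.

Divide $[0,1]$ into classes $c$ according to the type $\beta(c)$ of $\xi_n(t)$ and the value of $\lfloor Y_n^{u_i}(t)/s\rfloor$. Let $q_c$ be the measure of $c$, and let $\eta_c$ be the conditional law of $Y^{u_i}_n/s$ on $c$. By \eqref{eq:selfaffine}, the conditional law of $\phi^\omega_{u_i,\alpha}/s$ on $c$ is $\eta_c*\widetilde\nu_c$, where $\widetilde\nu_c$ is $\nu^{S^n\omega}_{\beta(c)}$ or its reflection. Hence (E3) gives
\begin{equation}\label{eq:sum}
	\sum_cq_cH(\eta_c*\widetilde\nu_c;2^{-\ell})\leqslant H(\nu^\omega_\alpha;2^{-Mn})-H(\nu^\omega_\alpha;s)+O(1)=\delta\ell+o(n).
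\end{equation}

Let $\eps_0>0$, and take $\kappa_0$ from Proposition \ref{prop:growth}. Since $S^n\omega$ has law $\PP$, the following two statements hold with probability tending to $1$. Every entropy on the left of \eqref{eq:sum} is at least $(\delta-\eps_0\kappa_0)\ell$. It is at least $(\delta+\kappa_0)\ell$ whenever $H(\eta_c;2^{-\ell})\geqslant\eps_0\ell$. By \eqref{eq:sum}, the classes of the latter kind then have total measure at most $2\eps_0$ for large $n$. Consequently
\begin{align*}
	H(Y_n^{u_i};2^{-Mn})&\leqslant H(Y_n^{u_i};s)+\log\#\cA+\sum_cq_cH(\eta_c;2^{-\ell})+O(1)\\
	&\leqslant H(Y_n^{u_i};s)+3\eps_0\ell+O(1).
\end{align*}
As $\eps_0$ is arbitrary, \eqref{eq:natural} completes the proof.
\end{proof}

\subsection{Varying the direction}

\begin{proof}[Proof of Lemma \ref{lem:key}]
By Proposition \ref{prop:uniform} it suffices to show that all $\delta_i$ equal $1$. We have $\delta_1=1$ because $\phi^\omega_{u_1,\alpha}$ is linear and non-constant. Assume that $i\geqslant2$ is the first index with $\delta:=\delta_i<1$. Put
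\[
	L:=1+\int b\,d\PP>\chi_i,\qquad M:=(g+1)L .
\]
We restrict $n$ to a subsequence along which the convergence in Proposition \ref{prop:conc} is almost sure, both for $L$ and for $M$.

Fix a typical $\omega^-$. This fixes the spaces $E_j$, their norm, and the variables $Y_n^v$. For large $n$, Lemma \ref{lem:rho} gives $\chi_{i-1}n-o(n)\leqslant\rho_n(\omega,w)\leqslant Ln$, uniformly over unit vectors $w\in E_{i-1}$. By \eqref{eq:Y} and Proposition \ref{prop:uniform} it follows that
\begin{equation}\label{eq:lower}
	H(Y_n^w;2^{-Ln})\geqslant H_n(\omega,w)-O(1)\geqslant\chi_{i-1}n-o(n),
\end{equation}
again uniformly in $w$.

Choose $u_*\in E_i\setminus E_{i-1}$, and let $u_\lambda$ be the multiple of $u_i(\omega^-,\lambda)$ which lies in the affine space $u_*+E_{i-1}$. By (Z3) and Egorov's theorem, there is a set $\Lambda$ of positive Lebesgue measure such that $U:=\{u_\lambda:\lambda\in\Lambda\}$ is bounded and
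\begin{equation}\label{eq:both}
	H(Y_n^u;2^{-Ln})=\delta\chi_in+o(n),\qquad H(Y_n^u;2^{-Mn})=\delta\chi_in+o(n)
\end{equation}
uniformly in $u\in U$.

If $u\in U$ and $\|u_\lambda-u\|\leqslant r$, then $|\langle\lambda,u\rangle|\leqslant r$ by (Z4). The set $U$ is bounded away from $0$, so this confines $\lambda$ to a set of measure $O(r)$. Hence a maximal $r$-separated subset of $U$ has at least $c/r$ elements, for some $c>0$. We take $r=2^{-gLn}$. As $U$ is a bounded subset of an affine space of dimension at most $g-1$, it is covered by $O(2^{(g-1)Ln})$ sets of diameter $2^{-Ln}$. For large $n$ we therefore find $u,u'\in U$ with
\[
	2^{-gLn}\leqslant\|u-u'\|\leqslant2^{-Ln}.
\]

Let $P:=\lfloor2^{Mn}Y_n^u\rfloor$ and $P':=\lfloor2^{Mn}Y_n^{u'}\rfloor$. By \eqref{eq:Y} we have $|Y_n^u-Y_n^{u'}|\leqslant2^{-Ln}$. So $P$ determines $\lfloor2^{Ln}Y_n^{u'}\rfloor$ up to $O(1)$ possibilities, and \eqref{eq:both} gives
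\[
	H(P,P')\leqslant H(Y_n^u;2^{-Mn})+H(Y_n^{u'};2^{-Mn})-H(Y_n^{u'};2^{-Ln})+O(1)=\delta\chi_in+o(n).
\]

Now put $w:=(u-u')/\|u-u'\|\in E_{i-1}$. By linearity, the pair $(P,P')$ determines $Y_n^w$ up to an error of $2^{-Mn}/\|u-u'\|\leqslant2^{-Ln}$. Hence \eqref{eq:lower} gives
\[
	H(P,P')\geqslant\chi_{i-1}n-o(n).
\]
This is impossible, since $\delta\chi_i<\chi_{i-1}$.
\end{proof}

\section{Hausdorff dimension of the graphs}\label{sec:dim}

\subsection{A mass estimate}

We pass from entropy to pointwise bounds by local entropy averages, a method of Hochman and Shmerkin \cite{HS}. The counting step is arranged as in \cite[Lemma 3.5]{Liu}.

\begin{lemma}\label{lem:mass}
The following holds for almost every $\omega$. Let $v\in E_i\setminus E_{i-1}$, $\alpha\in\cA$ and $\eps>0$, and write $\phi:=\phi^\omega_{v,\alpha}$. Then there is a Borel set $Z\subset[0,1]$ with $|Z|>1-\eps$ such that
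\[
	|Z\cap U\cap\phi^{-1}V|\leqslant r^{2-\theta_i-\eps}\qquad\text{and}\qquad|Z\cap\phi^{-1}V|\leqslant r^{1-\eps}
\]
for all small $r$ and all intervals $U,V$ of length $r$.
\end{lemma}

\begin{proof}
Let $\eta>0$, and let $C_1$ be the absolute constant in \eqref{eq:cond} below. By Lemma \ref{lem:key} there is an $m$ with $\int\overline D_m\,d\PP+C_1\leqslant\eta m$. For almost every $\omega$ we can choose $a\in\{0,\dots,m-1\}$ such that, with $n_k:=a+km$,
\begin{equation}\label{eq:residue}
	\lim_{K\to\infty}\frac1K\sum_{k<K}\big(\overline D_m(S^{n_k}\omega)+C_1\big)\leqslant\eta m .
\end{equation}
Indeed, the limit exists for each $a$, and the mean of these $m$ limits is $\int\overline D_m\,d\PP+C_1$.

Put $s_k:=\|v^{(n_k)}\|$, which is non-increasing in $k$, and define
\[
	p_k(t):=\frac{\big|\{t'\in\xi_{n_k}(t):|Y^v_{n_{k+1}}(t')-Y^v_{n_{k+1}}(t)|\leqslant3s_{k+1}\}\big|}{|\xi_{n_k}(t)|}.
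\]
This function is constant on the tiles of level $n_{k+1}$. By (E4), \eqref{eq:selfaffine} and \eqref{eq:Y},
\begin{equation}\label{eq:cond}
	\mathbb E(-\log p_k\,|\,\xi_{n_k})\geqslant H_m(S^{n_k}\omega,v^{(n_k)})-O(1)\geqslant\log\frac{s_k}{s_{k+1}}-\overline D_m(S^{n_k}\omega)-C_1 .
\end{equation}
Comparing the lengths of tiles, we also have $0\leqslant-\log p_k\leqslant b_k^*$, where $b_k^*:=\sum_{j=0}^mb(S^{n_k+j}\omega)$. Since $b$ is integrable, so is $\sum_{k\geqslant1}\min(1,(b^*_k/k)^2)$. Thus $\sum_k(b_k^*/k)^2<\infty$ for almost every $\omega$. None of these conditions on $\omega$ involves $v$.

The strong law for martingale differences therefore applies to $-\log p_k$. Together with \eqref{eq:residue}, \eqref{eq:cond} and Egorov's theorem, it yields a set $Z$ with $|Z|>1-\eps$ on which
\begin{equation}\label{eq:product}
	\prod_{k_0\leqslant k<k_1}p_k\leqslant\frac{s_{k_1}}{s_{k_0}}\,2^{2\eta mk_1}
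\end{equation}
for all large $k_1$ and all $k_0\leqslant k_1$.

Let $J$ be a tile of level $n_{k_0}$, let $V'$ be an interval of length $s_{k_1}$, and put $A:=J\cap\phi^{-1}V'$. For $t\in A$ and $k_0\leqslant k<k_1$, let $q_k(t)$ be the proportion of $\xi_{n_k}(t)$ covered by tiles of level $n_{k+1}$ which meet $A$. By \eqref{eq:Y} we have $q_k(t)\leqslant p_k(t)$. Summing over the tiles which meet $A$, from level $n_{k_1}$ back to level $n_{k_0}$, gives
\[
	\int_A\ \prod_{k_0\leqslant k<k_1}q_k(t)^{-1}\,dt\leqslant|J| .
\]
With \eqref{eq:product} we obtain
\begin{equation}\label{eq:box}
	|Z\cap J\cap\phi^{-1}V'|\leqslant|J|\,\frac{s_{k_1}}{s_{k_0}}\,2^{2\eta mk_1}.
\end{equation}

Take $k_0=\lfloor\log(1/r)/(m\chi)\rfloor$ and $k_1=\lfloor\log(1/r)/(m\chi_i)\rfloor$. By Lemma \ref{lem:rho},
\[
	|J|=r^{1+o(1)},\qquad s_{k_0}=r^{\theta_i+o(1)},\qquad s_{k_1}=r^{1+o(1)}.
\]
So $r^{-o(1)}$ pairs $(J,V')$ suffice to cover $(U\cap[0,1])\times V$, and \eqref{eq:box} gives the bound $r^{2-\theta_i-2\eta/\chi_i-o(1)}$. Taking $k_0=0$ instead gives $|Z\cap\phi^{-1}V|\leqslant r^{1-2\eta/\chi_i-o(1)}$. It remains to choose $\eta<\eps\chi_i/2$.
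\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
By Lemma \ref{lem:rho}, the partition $\xi_n$ has $2^{\chi n+o(n)}$ elements. The graph over each of them is covered by $2^{(\chi-\chi_i)n+o(n)}$ squares of side $2^{-\chi n}$. Hence the upper box dimension of $\Gamma_v$ is at most $2-\theta_i$, and so is the upper pointwise dimension of $\mu_v$ at almost every point.

By Lemma \ref{lem:mass} and the differentiation theorem for measures, the lower pointwise dimensions of $\mu_v$ and $\nu_v$ are almost everywhere at least $2-\theta_i$ and $1$. These bounds persist under restriction, translation and finite sums, so they hold for every vertical segment. The mass distribution principle now gives $\dim_H\Gamma_v\geqslant2-\theta_i$.
\end{proof}

\subsection{Local times and level sets}

We use the projection and slicing theorems of Marstrand and Mattila \cite[Theorems 7.7, 9.7 and 10.7]{Mattila}. If a compactly supported measure on $\R^2$ has finite $s$-energy for some $s>1$, then in almost every direction its projection is absolutely continuous and almost all of its conditional measures have finite $(s-1)$-energy. If a planar set has Hausdorff dimension $s\geqslant1$, then in each direction Lebesgue almost every line meets it in dimension at most $s-1$.

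\begin{proof}[Proof of Theorem \ref{thm:local}]
The conclusion of Lemma \ref{lem:mass} depends only on $\omega^-$. Fix an $\omega^-$ for which it holds, and normalise $|h|=1$. Call $v\in E_i\setminus E_{i-1}$ \emph{regular} if, for every $\alpha$, the law of $\phi^\omega_{v,\alpha}$ is absolutely continuous and the following holds: for every tile $J\subset[0,1]$ and almost every $t\in J$, the level set through $t$ meets $J$ in dimension at least $1-\theta_i$.

A regular class satisfies the assertion of the theorem. The lower bound for level sets holds because every vertical segment is exhausted by tiles. The upper bound holds for Lebesgue almost every level by Theorem \ref{thm:dim}, and hence for $\nu_v$-almost every level.

Let $w\in E_i\setminus E_{i-1}$. Then
\[
	\phi^\omega_{w-ch,\alpha}(t)=\phi^\omega_{w,\alpha}(t)-c\,h_\alpha t ,
\]
which is a linear projection of the graph of $\phi^\omega_{w,\alpha}$. For $Z$ as in Lemma \ref{lem:mass}, the lift of Lebesgue measure on $Z\cap J$ to this graph has finite $(2-\theta_i-2\eps)$-energy. Letting $\eps\to0$ along a sequence, we conclude that $w-ch$ is regular for almost every $c\in\R$.

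By (Z4), the map
\[
	w\longmapsto w-c(\lambda,w)\,h,\qquad c(\lambda,w):=\frac{\langle\lambda,w\rangle}{\langle\lambda,h\rangle},
\]
is a linear projection of $E_i$ onto $E_i^0$. For fixed $w\notin E_1$, the function $c(\,\cdot\,,w)$ is a non-constant quotient of linear forms, so it pulls null sets back to null sets. By (Z3), the class $w-c(\lambda,w)h$ is therefore regular for almost every $\lambda$. Regularity is a Borel condition on $(\omega,v)$, and Fubini's theorem finishes the proof. The statement about $u_2$ follows because $E_2^0=\R u_2$.
\end{proof}

\subsection{Ergodic integrals}

\begin{proof}[Proof of Theorem \ref{thm:integrals}]
The sequence $\overline D_n\circ S^{-n}$ is subadditive over $S^{-1}$. By Lemma \ref{lem:key} and Kingman's theorem, $\overline D_n(S^{-n}\omega)=o(n)$ almost surely. Let $v:=v(F)$. Lemma \ref{lem:rho} gives $\|v^{(-n)}\|=2^{\chi\theta n+o(n)}$, and therefore
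\begin{equation}\label{eq:large}
	H_n(S^{-n}\omega,v^{(-n)})=\chi\theta n+o(n).
\end{equation}
The entropy in \eqref{eq:large} is taken at the fixed scale $\|v\|$.

Let $\sigma_T$ be the law of $\int_0^tF(f_ax)\,da$ for $t$ uniform in $[0,T]$. The orbit segment is covered by $T^{o(1)}$ tiles of level $-\lfloor\chi^{-1}\log T\rfloor$. By \eqref{eq:approx}, the measure $\sigma_T$ is thus carried by an interval of length $T^{\theta+o(1)}$.

For $\eta>0$, all but $o(T)$ of the segment consists of complete tiles of level $-\lfloor(1-\eta)\chi^{-1}\log T\rfloor$. By \eqref{eq:large} and concavity, the law of $\Phi_v(x,t)$ has entropy at least $((1-\eta)\theta-o(1))\log T$ at scale $1$. By (E1) and (E2), the error in \eqref{eq:approx} changes this entropy by $o(\log T)$. Since $\eta$ is arbitrary, $H(\sigma_T;1)\geqslant(\theta-o(1))\log T$.

Put $W(y):=-\log\sigma_T([y-1,y+1])$. The bound on the support and (E4) give
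\[
	\int2^{W}d\sigma_T\leqslant T^{\theta+o(1)},\qquad\int W\,d\sigma_T\geqslant(\theta-o(1))\log T .
\]
By the first inequality, the positive part of $W/\log T-\theta$ has mean $o(1)$. By the second, so does the negative part. Markov's inequality now gives the claim.
\end{proof}

\section{Limit distributions in genus two}\label{sec:two}

The argument in this section is modelled on Erd\H os's proof of singularity for Pisot Bernoulli convolutions \cite{Erdos}. The characters come from a map to a torus, of the kind studied by Fathi \cite{Fathi} for pseudo-Anosov homeomorphisms. We assume $g=2$, and we write $\Phi:=\Phi_{u_2}$ and $\mathrm e(y):=e^{2\pi\sqrt{-1}\,y}$. Integrals over $X$ are taken with respect to area.

\begin{lemma}\label{lem:character}
For almost every $X$ there are a measurable function $G$ on $X$ with $|G|=1$ and numbers $p,q\in\R$ such that $0<|\int G|<1$ and
\begin{equation}\label{eq:character}
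	G(f_tx)\,\overline{G(x)}=\mathrm e\big(pt+q\,\Phi(x,t)\big)
\end{equation}
along all vertical segments.
\end{lemma}

\begin{proof}
Exchanging the two foliations, each stable class $w$ defines a continuous cocycle $\Psi_w$ over the horizontal flow, with the same properties as $\Phi_v$; see \cite{Bufetov}. Split $a\in H^1(X,\Z)$ into its unstable and stable parts $a^u$ and $a^s$. Along a path made of horizontal and vertical segments, add up $\Phi_{a^u}$ over the vertical sides and $\Psi_{a^s}$ over the horizontal sides. For a loop the result is the value of $a$ on it, which is an integer. Paths from a base point therefore define a continuous map $P_a$ from the regular part of $X$ to $\R/\Z$, and $P_a$ is non-constant if $a\neq0$.

The maps $P_a$ are additive in $a$, so they combine to a map $P$ into the torus $H_1(X,\R)/H_1(X,\Z)$. In linear coordinates dual to the Oseledets basis, the image of a small rectangle is a product of two graphs of continuous functions. Hence $P$ maps area to a singular measure. This measure is not Haar measure, so it has a non-zero Fourier coefficient at some $a\neq0$.

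Put $G:=\mathrm e(P_a)$. Then $0<|\int G|<1$. Since $g=2$, we have $a^u\in\operatorname{span}(u_1,u_2)$, and \eqref{eq:character} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Write $G^0:=G-\int G$. By Avila and Forni \cite{AF}, the vertical flow on almost every surface is weakly mixing. Therefore
\begin{equation}\label{eq:wm}
	\frac1{2R}\int_{-R}^R|\langle G^0\circ f_t,G^0\rangle|^2\,dt\longrightarrow0\qquad(R\to\infty).
\end{equation}
The integer class in Lemma \ref{lem:character} can be chosen measurably. So there are a $c>0$ and a set $\mathcal K$ of surfaces of positive measure on which $c\leqslant|\int G|\leqslant1-c$ and \eqref{eq:wm} is uniform.

By ergodicity of the Teichm\"uller flow, almost every $X$ is moved into $\mathcal K$ by arbitrarily strong vertical stretchings. Pulling back, we obtain functions $G_k$ on $X$ which satisfy \eqref{eq:character} with numbers $p_k,q_k$, and for which
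\[
	\int_{-R}^R|\langle G_k^0\circ f_t,G_k^0\rangle|^2\,dt\longrightarrow0\qquad(k\to\infty)
\]
for every fixed $R$. We may assume that $|\int G_k|^2$ tends to a limit $z\in(0,1)$.

The operator norm of a Gram kernel is at most its Hilbert--Schmidt norm. Hence
\begin{equation}\label{eq:gram}
	\sup_{\|\psi\|_2\leqslant1}\int_0^R|\langle G_k^0\circ f_t,\psi\rangle|^2dt\leqslant\Big(\int_0^R\!\!\int_0^R|\langle G_k^0\circ f_{t-s},G_k^0\rangle|^2\,ds\,dt\Big)^{1/2}\longrightarrow0 .
\end{equation}
Taking $R$ small and using the strong continuity of the flow on $L^2(X)$, we see that $G_k^0\to0$ weakly. For $\psi\in L^2(X)$ we have
\[
	\big\langle(G_k\circ f_t)\,\overline{G_k},\psi\big\rangle=\langle G_k^0\circ f_t,\,G_k\psi\rangle+\Big(\int G_k\Big)\langle\overline{G_k},\psi\rangle .
\]
By \eqref{eq:gram}, the first term tends to $0$ in $L^2([0,R],dt)$. The second term tends to $z\langle1,\psi\rangle$. We pass to a subsequence by a diagonal argument over a countable dense set of $\psi$ and over integers $R$. For almost every $t>0$ we then have
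\begin{equation}\label{eq:weak}
	\mathrm e\big(p_kt+q_k\Phi(\,\cdot\,,t)\big)\longrightarrow z\qquad\text{weakly in }L^2(X).
\end{equation}

Fix such a $t$. If $\Phi(\,\cdot\,,t)$ were constant on a set of positive area, then integrating \eqref{eq:weak} over that set would give $z=1$. So the law of $\Phi(\,\cdot\,,t)$ has no atoms.

Next, $|q_k|\to\infty$. Otherwise a subsequence of the functions in \eqref{eq:weak} would converge pointwise to a function of modulus $1$, which again gives $z=1$. If the law had a non-zero absolutely continuous part, there would be a set $A\subset X$ of positive area on which $\Phi(\,\cdot\,,t)$ has an absolutely continuous law. By the Riemann--Lebesgue lemma, the integrals over $A$ of the functions in \eqref{eq:weak} would tend to $0$. This contradicts $z>0$.

Thus, for almost every $X$ and almost every $t>0$, the law of $\Phi(\,\cdot\,,t)$ is singular and has no atoms. Up to scaling, it is the law of $\Phi(\,\cdot\,,1)$ on the surface obtained from $X$ by dividing vertical lengths by $t$ and multiplying horizontal lengths by $t$. The Masur--Veech measure is invariant under this operation, so the theorem follows from Fubini's theorem.
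\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} A. Avila and G. Forni. Weak mixing for interval exchange transformations and translation flows. \emph{Ann. of Math.} 165 (2007), 637--664.

\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz. Exponential mixing for the Teichm\"uller flow. \emph{Publ. Math. IH\'ES} 104 (2006), 143--211.

\bibitem{AV} A. Avila and M. Viana. Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture. \emph{Acta Math.} 198 (2007), 1--56.

\bibitem{BBR} K. Bara\'nski, B. B\'ar\'any and J. Romanowska. On the dimension of the graph of the classical Weierstrass function. \emph{Adv. Math.} 265 (2014), 32--59.

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.} 216 (2019), 601--659.

\bibitem{Bufetov} A. I. Bufetov. Limit theorems for translation flows. \emph{Ann. of Math.} 179 (2014), 431--499.

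\bibitem{Erdos} P. Erd\H os. On a family of symmetric Bernoulli convolutions. \emph{Amer. J. Math.} 61 (1939), 974--976.

\bibitem{Fathi} A. Fathi. Some compact invariant sets for hyperbolic linear automorphisms of torii. \emph{Ergodic Theory Dynam. Systems} 8 (1988), 191--204.

\bibitem{Forni} G. Forni. Deviation of ergodic averages for area-preserving flows on surfaces of higher genus. \emph{Ann. of Math.} 155 (2002), 1--103.

\bibitem{Hochman} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{HS} M. Hochman and P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{Ledrappier} F. Ledrappier. On the dimension of some graphs. \emph{Contemp. Math.} 135 (1992), 285--293.

\bibitem{LPTX} J. Li, W. Pan, Y. Tong and D. Xu. Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744.

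\bibitem{Liu} P. Liu. Hausdorff dimension of graphs of Weierstrass-type functions. arXiv:2612.15169.

\bibitem{MMY} S. Marmi, P. Moussa and J.-C. Yoccoz. Affine interval exchange maps with a wandering interval. \emph{Proc. London Math. Soc.} 100 (2010), 639--669.

\bibitem{Mattila} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{McMullen} C. McMullen. The Hausdorff dimension of general Sierpi\'nski carpets. \emph{Nagoya Math. J.} 96 (1984), 1--9.

\bibitem{PU} F. Przytycki and M. Urba\'nski. On the Hausdorff dimension of some fractal sets. \emph{Studia Math.} 93 (1989), 155--186.

\bibitem{RS} H. Ren and W. Shen. A dichotomy for the Weierstrass-type functions. \emph{Invent. Math.} 226 (2021), 1057--1100.

\bibitem{Shen} W. Shen. Hausdorff dimension of the graphs of the classical Weierstrass functions. \emph{Math. Z.} 289 (2018), 223--266.

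\bibitem{Veech} W. A. Veech. Gauss measures for transformations on the space of interval exchange maps. \emph{Ann. of Math.} 115 (1982), 201--242.

\bibitem{Wu} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. Preprint, 2025.

\bibitem{Zorich96} A. Zorich. Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents. \emph{Ann. Inst. Fourier} 46 (1996), 325--370.

\bibitem{Zorich97} A. Zorich. Deviation for interval exchange transformations. \emph{Ergodic Theory Dynam. Systems} 17 (1997), 1477--1499.

\end{thebibliography}

\end{document}
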